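\documentclass[aps,prl,reprint,floatfix]{revtex4-1}
\usepackage{amsmath,amssymb}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\av}[1]{\langle #1\rangle}

\begin{document}

\title{Exact striped ground states of dipolar, Coulomb and other frustrated Ising ferromagnets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that periodic stripes are the only ground states of an Ising ferromagnet frustrated by an isotropic repulsion, in any dimension $d\ge2$, whenever the optimal stripe width is finite and exceeds a bound that depends on $d$ alone. The repulsion may be any positive superposition of Yukawa potentials, in particular any decaying power law with exponent $\alpha\ge d-2$. Earlier proofs on the lattice required $\alpha\ge d+2$. The result settles the stripe conjecture for the two dimensional dipolar model and for the Coulomb frustrated ferromagnets in two and three dimensions, at all sufficiently large ferromagnetic couplings.
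\end{abstract}
\maketitle

Magnetic films, ferrofluids, Langmuir monolayers and block copolymers have little in common on the microscopic scale, yet all of them order into stripes~\cite{seul,debell}. The usual explanation is that a short-range attraction competes with a repulsion of longer range. This accounts for the appearance of a length scale, but not for the choice of a one dimensional pattern among all patterns with that scale.

The standard model of the competition has spins $s_x=\pm1$ on the lattice $\Z^d$ and the Hamiltonian
\begin{equation}
\label{ham}
H=J\sum_{\langle x,y\rangle}(1-s_xs_y)+\frac12\sum_{x\ne y}V(x-y)s_xs_y .
\end{equation}
With $V=|x|^{-\alpha}$ it describes a dipolar film for $d=2$, $\alpha=3$~\cite{macisaac} and frustrated phase separation of charges for $d=2,3$, $\alpha=1$~\cite{low,grousson}. Simulations and comparisons of trial states point to striped ground states in these cases. Edlund and Nilsson Jacobi~\cite{edlund} argued that stripes are in fact universal for isotropic potentials. They rounded the Fourier modes that minimize the spherical model to $\pm1$, and observed that the rounding error tends to be smallest for stripes (see also~\cite{nussinov}). The argument is heuristic, since it gives no sharp bound on the energy of a general configuration.

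Proofs have been limited to other cases. Giuliani, Lebowitz and Lieb treated the chain by reflection positivity~\cite{gll}. For $d\ge2$ and $J$ just below the ferromagnetic transition, stripes were established by Giuliani and Seiringer for $\alpha>2d$~\cite{gs} and by Daneri and Runa for $\alpha\ge d+2$~\cite{dr}, with continuum counterparts in~\cite{gr,dr,kerschbaum,dr24}. For the dipolar model at large $J$, Fermi and Giuliani showed that stripes are optimal among states whose domain walls are straight lines~\cite{fg}. Very recently Reggiani proved that lamellae minimize the continuum energy consisting of a perimeter and a Coulomb or Yukawa term~\cite{reg1,reg2}. His bounds are sharp at a width that varies continuously with the coupling, whereas on a lattice the width is an integer and has to stay optimal over a whole interval of $J$. In this Letter we solve the lattice problem for wide stripes, for a class of potentials that contains the dipolar and Coulomb cases.

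We consider $d\ge2$ and potentials of the form
\begin{equation}
\label{class}
\begin{split}
V(x)&=\int_{[0,\infty)}G_m(x)\,d\nu(m),\\
G_m(x)&=\int_0^\infty(4\pi t)^{-d/2}e^{-m^2t-|x|^2/4t}\,dt ,
\end{split}
\end{equation}
where $\nu\neq0$ is a positive measure with $V(e_1)<\infty$ and $e_1,\dots,e_d$ are the unit vectors. Here $G_m$ is the Yukawa potential of mass $m$, with Fourier transform $1/(|k|^2+m^2)$. By scaling, $d\nu\propto m^{\alpha-d+1}dm$ gives $|x|^{-\alpha}$ for every $\alpha>d-2$. For $d\ge3$ a point mass at $0$ gives $\alpha=d-2$.

Configurations are periodic, with arbitrary periods. We write $s_y=\sum_k\hat s(k)e^{ik\cdot y}$ with $k\in(-\pi,\pi]^d$, and set $\av{F}=\sum_k|\hat s(k)|^2F(k)$, so that $\av1=1$. The correlation $\Gamma(x)=\av{e^{ik\cdot x}}$ is the mean of $s_ys_{y+x}$ over $y$, and the energy per site is
\begin{equation}
\label{energy}
E(s)=J\sum_{i}[1-\Gamma(e_i)]+\frac12\int\av{\hat G_m}\,d\nu(m),
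\end{equation}
where $\hat G_m(k)=\sum_{x\ne0}G_m(x)e^{ik\cdot x}$ and $m=0$ is understood as a limit. This is the energy of~\eqref{ham} if $V$ is summable, and its Ewald sum otherwise. To see that it is well defined, split the $t$ integral in~\eqref{class} at $t=1$ and apply Poisson summation to the part $t>1$. For $m\le1$ and $k\in[-\pi,\pi]^d$ this gives
\begin{equation}
\label{ewald}
\hat G_m(k)=\frac1{|k|^2+m^2}-\int_1^\infty\frac{e^{-m^2t}\,dt}{(4\pi t)^{d/2}}+Q_m(k),
\end{equation}
where $Q_m$ and each of its derivatives are bounded uniformly in $m$. The integral is at most $e^{1/4}G_m(e_1)$. For $m>1$ the standard bound $G_m(x)\le e^{-m(|x|-1)}G_m(e_1)$ shows that $|\hat G_m|$ is at most a constant times $G_m(e_1)$. Hence $E(s)>-\infty$, and $E(s)$ is finite when $s$ has zero mean.

Let $s^h$ denote stripes of width $h$, that is $(-1)^{\lfloor x_1/h\rfloor}$ or any of its translates and lattice rotations. Let $J_h$ be the coupling at which $E(s^h)=E(s^{h+1})$, and put $J_c=\sum_{x_1>0}x_1V(x)\le\infty$. We call a plaquette a corner if $s_y-s_{y+e_i}-s_{y+e_j}+s_{y+e_i+e_j}\ne0$, and write $\rho(s)$ for the number of corners per site. Our main result is the following.

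\emph{There is an integer $h_0$, depending only on $d$, such that for every potential~\eqref{class} the couplings $J_h$, $h\ge h_0$, increase strictly to $J_c$. If $h>h_0$ and $J_{h-1}\le J\le J_h$, every periodic configuration satisfies
\begin{equation}
\label{main}
E(s)\ge E(s^h)+\kappa\,\rho(s),
\end{equation}
where $\kappa>0$ depends only on $d$ and $V$. For $J_{h-1}<J<J_h$ the minimizers of $E$ are exactly the stripes of width $h$. For $J=J_h$ they are exactly the stripes of widths $h$ and $h+1$.}

To prove this it suffices to treat $J=J_h$, $h\ge h_0$, because $E(s)-E(s^h)$ is affine in $J$. Both $J_h$ and the value of $E(s)-E(s^h)$ at $J_h$ are linear in $\nu$. We may therefore take $V=G_m$ with $m>0$, provided that $h_0$ is independent of $m$ and the bounds survive as $m\to0$. As in~\cite{reg1}, we split the potential into a positive part of range $h$, controlled by the number of domain walls, and a remainder whose transform vanishes on the stripes. Our remainder has to vanish on two stripe states at once, and as a result it changes sign. We show that its average is nevertheless nonnegative, because a sum of an odd number of spins cannot be zero. Below, $c$ and $C$ are positive constants that depend only on $d$.

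We begin with a chain. For $\mu>0$ the potential $e^{-\mu|n|}/2\mu$ has the transform
\begin{equation}
\label{g}
g_\mu(q)=\frac{\sinh\mu}{\mu(\sigma+\lambda)}=\sum_{n\in\Z}\frac1{(q+2\pi n)^2+\mu^2},
\end{equation}
where $\sigma=2\cosh\mu-2$ and $\lambda=2-2\cos q$. Define
\begin{align*}
a(q)&=\cos\tfrac q2+\cos(h+\tfrac12)q=2\cos\tfrac{hq}2\cos\tfrac{(h+1)q}2,\\
b(q)&=a(q)\cos\tfrac q2\\
&=\tfrac12[1+\cos q+\cos hq+\cos(h+1)q],
\end{align*}
and let $a_\mu=a(i\mu)$, $b_\mu=b(i\mu)$. Both $a$ and $b$ vanish at the odd multiples of $\pi/h$ and of $\pi/(h+1)$, which are the wave numbers of $s^h$ and $s^{h+1}$. We split $g_\mu=w_\mu+p_\mu$ with $p_\mu=b\,g_\mu/b_\mu$. The Fourier coefficients of $p_\mu$ are nonnegative. For an integer $N\ge1$, those of $(\cosh N\mu-\cos Nq)g_\mu$ are $\sinh[\mu(N-|n|)_+]/2\mu$. Thus $w_\mu$ has the coefficients
\begin{equation}
\label{w}
w_{\mu,n}=\frac1{4\mu b_\mu}\sum_{N=1,h,h+1}\sinh[\mu(N-|n|)_+],
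\end{equation}
which are positive for $|n|\le h$ and zero otherwise.

For $1\le\ell\le h$ let $I_\ell=\{1,\dots,\ell\}\cup\{h+1,\dots,h+\ell+1\}$ and $B_\ell(q)=|\sum_{n\in I_\ell}e^{iqn}|^2$. The key identity is
\begin{equation}
\label{key}
p_\mu=\frac{a^2g_\mu}{a_\mu^2}+\sum_{\ell=1}^h\gamma_\ell\,(B_\ell-1),
\end{equation}
with the positive weights
\begin{equation}
\label{gamma}
\gamma_h=\frac{\sinh\mu}{4\mu a_\mu^2},\qquad
\gamma_\ell=\frac{\sigma\sinh\mu(h-\ell)}{4\mu a_\mu^2}\quad(\ell<h).
\end{equation}
To verify it, put $y_\ell=\cos(\ell+\frac12)q$ and
\begin{equation*}
z_\ell=\frac{y_0-y_\ell}\lambda,\quad
\zeta_\ell=\frac1{\sigma+\lambda}\left[\frac{\cosh(\ell+\frac12)\mu}{\cosh\frac12\mu}\,y_0-y_\ell\right].
\end{equation*}
The two blocks of $I_\ell$ have centers $h+\frac12$ apart, so $\lambda B_\ell=4-4y_0y_\ell+4y_h(y_0-y_\ell)$. With $\lambda=4-4y_0^2$ and $a=y_0+y_h$ this becomes $B_\ell-1=4az_\ell$. The definitions also give $p_\mu-a^2g_\mu/a_\mu^2=a\zeta_h\sinh\mu/(\mu a_\mu^2)$. Both $z_\ell$ and $\zeta_\ell$ vanish at $\ell=-1,0$, and their second differences in $\ell$ are $y_\ell$ and $y_\ell+\sigma\zeta_\ell$. Solving the recursion for $\zeta_\ell-z_\ell$ yields
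\begin{equation*}
\zeta_h=z_h+\sigma\sum_{\ell=1}^{h-1}\frac{\sinh\mu(h-\ell)}{\sinh\mu}\,z_\ell ,
\end{equation*}
which proves~\eqref{key}. Now $\av{B_\ell}$ is the mean square of a sum of $2\ell+1$ spins and is therefore at least $1$. (This is a hypermetric inequality~\cite{deza}.) Every periodic chain thus obeys
\begin{equation}
\label{chain}
\av{p_\mu}\ge\av{a^2g_\mu}/a_\mu^2\ge0 .
\end{equation}

We return to $d$ dimensions. By Poisson summation, the sum of $G_m$ over the lattice plane $x_1=n\ne0$ is $\sum_\mu e^{-\mu|n|}/2\mu$. Here and below $\sum_\mu$ runs over $\mu=(m^2+4\pi^2|z|^2)^{1/2}$, $z\in\Z^{d-1}$, with multiplicity. On each axis we therefore have
\begin{equation}
\label{axis}
\hat G_m(qe_i)=w(q)+\sum_\mu p_\mu(q),
\end{equation}
where $w$ is an even trigonometric polynomial of degree $h$ with coefficients $w_n=\sum_\mu w_{\mu,n}>0$ for $1\le|n|\le h$. For functions $f$ of one variable and $F$ of $d$ variables, let
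\begin{align*}
Sf(k)&=\textstyle\sum_if(k_i)-(d-1)f(0),\\
XF(k)&=F(k)-\textstyle\sum_iF(k_ie_i)+(d-1)F(0).
\end{align*}
If $F=f$ on every axis, then $F=Sf+XF$. This is a Fourier form of the separation into one dimensional slices and a cross term used in~\cite{gr,dr}. Set
\begin{equation}
\label{P}
P=\hat G_m-Sw=X\hat G_m+\sum_\mu Sp_\mu
\end{equation}
and $D_i(n)=n[1-\Gamma(e_i)]-[1-\Gamma(ne_i)]$. Two unequal spins on a line are separated by at least one domain wall. Hence $D_i(n)\ge0$, with equality exactly when no $n$ consecutive bonds in direction $i$ contain two walls. At $J=\sum_{n=1}^hnw_n$ the energy~\eqref{energy} equals $\frac12w(0)+\sum_i\sum_{n=1}^hw_nD_i(n)+\frac12\av P$, and the last two terms vanish for both $s^h$ and $s^{h+1}$. It follows that
\begin{equation}
\label{Jh}
J_h=\sum_{n=1}^hnw_n ,
\end{equation}
and that at this coupling
\begin{equation}
\label{excess}
E(s)-E(s^h)=\sum_i\sum_{n=1}^hw_nD_i(n)+\tfrac12\av P .
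\end{equation}

The main task is to bound $\av P$. We measure the distance from the axes by
\begin{equation*}
\Theta_r(k)=\sum_{i<j}\theta(rk_i)\theta(rk_j),\qquad\theta(u)=\min(1,u^2),
\end{equation*}
which increases with $r$, and claim that for $h\ge h_0(d)$ and all $m>0$
\begin{equation}
\label{goal}
\av P\ge c\,e^{-Cm}\av{\Theta_1}.
\end{equation}

Three elementary estimates will be needed. By switching on the coordinates one at a time, $XF$ can be written as a sum over $i<j$ of mixed differences of $F$. In each of them the $i$th and $j$th variables go from $0$ to $k_i$ and $k_j$, the first $i-1$ variables are held at $k_1,\dots,k_{i-1}$, and the others at $0$. An even function satisfies $|f(q)-f(0)|\le\min(2\sup|f|,\,q^2\sup|f''|)$. Applying this in both variables gives, for $F$ even in each variable,
\begin{equation}
\label{smooth}
|XF|\le C\|F\|\Theta_h,\quad
\|F\|=\max_{n\le4}\sup_{[-\pi,\pi]^d}\frac{|\nabla^nF|}{h^n}.
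\end{equation}
Second, let $\phi_x(k)=\prod_i\cos k_ix_i$ and $v_i=1-\cos k_ix_i$. The same mixed differences give $|X\phi_x|\le\sum_{i<j}v_iv_j$ and $|Xe^{ik\cdot x}|\le2\sum_{i<j}(v_iv_j)^{1/2}$, so that
\begin{equation}
\label{upper}
|X\phi_x|+|Xe^{ik\cdot x}|^2\le C(1+|x|/r)^4\,\Theta_r .
\end{equation}
Third, all terms in $X\phi_x=\sum_jv_j(1-\prod_{i<j}\cos k_ix_i)$ are nonnegative. Any two coordinates may be taken first, so $X\phi_x\ge\max_{i<j}v_iv_j\ge0$. For $|q|\le\pi$ and integer $r$, the mean of $1-\cos qn$ over $n=1,\dots,r$ is at least $c\,\theta(rq)$. This follows from $1-\cos qn\ge2(qn/\pi)^2$ if $r|q|\le\pi$, and from $\sum_{n=1}^r\cos qn\le\pi/(2|q|)$ otherwise. Therefore
\begin{equation}
\label{lower}
\sum_{x\in\{1,\dots,r\}^d}X\phi_x\ge c\,r^d\,\Theta_r .
\end{equation}

Masses much larger than $1/h$ can be handled along the lattice diagonals. Let $p_{\mu,n}$ be the coefficients of $p_\mu$ and
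\begin{equation*}
F(k)=2^{-d}\sum_{\omega\in\{\pm1\}^d}p_\mu(\omega\cdot k)=\sum_np_{\mu,n}\,\phi_{(n,\dots,n)}(k).
\end{equation*}
Applying~\eqref{chain} to the chains $n\mapsto s_{y+n\omega}$ gives $\av F\ge0$. Since $F=Sp_\mu+XF$, we get $\av{Sp_\mu}\ge-\av{XF}$. The sequence $p_{\mu,n}$ is the convolution of $e^{-\mu|n|}/(2\mu b_\mu)$ with the coefficients of $b$, which are nonnegative, add up to $2$ and vanish for $|n|>h+1$. Using~\eqref{upper} and $b_\mu\ge e^{\mu h}/4$ we find, for $1\le r\le h$ and $\mu\ge1/r$,
\begin{equation}
\label{diag}
\av{Sp_\mu}\ge-Cr^2(h/r)^4e^{-\mu h}\av{\Theta_r}.
\end{equation}

Suppose first that $mh\ge M$, with $M\ge1$ to be chosen, and take $r=\lceil1/m\rceil\le h$. On $\{1,\dots,r\}^d$ we have $G_m\ge c\,r^{2-d}e^{-C_1m}$ with $C_1=C_1(d)$. This is seen by restricting $t$ in~\eqref{class} to $[r^2,2r^2]$ if $m<1$ and to $[1/m,2/m]$ if $m\ge1$. We insert~\eqref{lower} in $X\hat G_m=\sum_{x\neq0}G_m(x)X\phi_x$, and sum~\eqref{diag} using $\mu\ge m/2+\pi|z|$. Then~\eqref{P} gives
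\begin{equation*}
\av P\ge r^2\left[c\,e^{-C_1m}-C(mh)^4e^{-mh/2}\right]\av{\Theta_r}.
\end{equation*}
For $h\ge4C_1$ we have $e^{-C_1m}\ge e^{-mh/4}$, so the second term is less than half the first once $M=M(d)$ is large enough. We fix such an $M$, and~\eqref{goal} holds in this case.

Now let $\beta=mh\le M$, and take $h\ge M$ so that $m\le1$. In this case we extend each term of~\eqref{key}, with $\mu=m$, to a nearly radial function of $k$. For the first term we use
\begin{equation*}
A(k)=\frac{a(|k|)^2}{a_m^2}\left[\frac1{|k|^2+m^2}+\frac{\prod_i\epsilon(k_i)}{\epsilon(0)^{d-1}}\right]\ge0,
\end{equation*}
where $\epsilon(q)=g_m(q)-1/(q^2+m^2)$. By~\eqref{g}, $\epsilon\ge c$ on $[-\pi,\pi]$, and $\epsilon$ and its derivatives are bounded there uniformly in $m$. On the axes $A=a^2g_m/a_m^2$.

To extend $B_\ell$, center the set $I_\ell$ by subtracting $\lfloor(h+\ell)/2\rfloor$, and let $\tau(q)$ be the sum of $e^{iqn}$ over the centered set. It is a Riemann sum for the transform of two intervals of length $\ell$ centered at $\pm h/2$. That transform is $hf_t(hq)$, where
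\begin{equation*}
f_t(u)=\frac4u\cos\frac u2\,\sin\frac{tu}2,\qquad t=\ell/h .
\end{equation*}
For $n\le4$ and $|q|\le\pi$, the $n$th derivatives of $\tau(q)$ and $hf_t(hq)$ differ by at most $Ch^n(1+h|q|)$, the error of the Riemann sum. Each of them is also at most $Ch^n/|q|$, by summation and integration by parts. Fix a smooth even function $\chi$ equal to $1$ on $[-1,1]$ and to $0$ outside $[-2,2]$. For $1\le K\le h$ put $\Phi(q)=\chi(hq/K)\,hf_t(hq)$ and
\begin{equation*}
\hat T_\ell(k)=\Phi(|k|)+(\tau-\Phi)(k_1+\dots+k_d),
\end{equation*}
where $\Phi$ is continued with period $2\pi$ in the second term. Then $\hat T_\ell$ is smooth and periodic, and equals $\tau$ on every axis. Using the first bound for $h|q|\le2K$ and the second for $h|q|\ge K$ gives
\begin{equation}
\label{Tapprox}
\|\hat T_\ell-hf_t(h|k|)\|\le C(K+h/K).
\end{equation}
The Fourier coefficients $T_\ell(x)$ are real and obey
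\begin{equation}
\label{Tsum}
\sum_x|T_\ell(x)|(1+|x|/h)^4\le C_Kh ,
\end{equation}
where $C_K$ depends only on $d$ and $K$. Indeed, $\Phi(|k|)$ contributes $h^{1-d}\Psi(x/h)$ with $\Psi$ rapidly decreasing, uniformly in $t$. The second $\Phi$ contributes a term of the same kind with $d=1$ along the diagonal, and $\tau$ contributes $2\ell+1$ unit coefficients with $|x|\le Ch$.

The parity argument survives this extension, although the $T_\ell(x)$ are not integers. Let
\begin{equation*}
\xi_y(x)=s_{y+x}-\sum_is_{y+x_ie_i}+(d-1)s_y .
\end{equation*}
Since $\hat T_\ell=\tau$ on the axes, the sum of $T_\ell$ over the plane $x_i=n$ is $1$ for $2\ell+1$ values of $n$ and $0$ for the others. Consequently $\sum_xT_\ell(x)[s_{y+x}-\xi_y(x)]$ is a sum of $2d-1$ odd integers, and is itself odd. An odd integer $N$ satisfies $(N+\delta)^2\ge1-2|\delta|$ for all real $\delta$, whence
\begin{equation*}
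\Big[\sum_xT_\ell(x)s_{y+x}\Big]^2\ge1-2\sum_x|T_\ell(x)|\,|\xi_y(x)| .
\end{equation*}
As $\xi$ is an integer, $|\xi|\le\xi^2$, and the mean of $\xi_y(x)^2$ over $y$ is $\av{|Xe^{ik\cdot x}|^2}$. With~\eqref{upper} and~\eqref{Tsum} we obtain $\av{|\hat T_\ell|^2}\ge1-C_Kh\av{\Theta_h}$. The same holds for every coordinate reflection of $T_\ell$. Let $Z$ be the average of $\sum_\ell\gamma_\ell(|\hat T_\ell|^2-1)$ over all sign changes of $k_1,\dots,k_d$. By~\eqref{gamma}, $\sum_\ell\gamma_\ell\le C$ for $\beta\le M$, and so
\begin{equation}
\label{Z}
\av Z\ge-C_Kh\av{\Theta_h}.
\end{equation}
According to~\eqref{key}, $A+Z=p_m$ on the axes. With $R=\hat G_m-A-Z$, which is even in each variable, equation~\eqref{axis} gives
\begin{equation}
\label{Psplit}
P=A+Z+XR+\sum_{\mu\ne m}Sp_\mu .
\end{equation}

The loss of order $h$ in~\eqref{Z} is outweighed by a gain of order $h^2$ from $XR$. To show this, write $u=h|k|$ and
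\begin{equation}
\label{Y}
\begin{split}
Y_t(u)&=\frac{\cosh\beta t-\cos tu}{u^2+\beta^2}\\
&=\int_0^t\cosh\beta(t-t')\,\frac{\sin t'u}u\,dt' .
\end{split}
\end{equation}
Error terms now refer to the norm in~\eqref{smooth}, which satisfies $\|F_1F_2\|\le C\|F_1\|\|F_2\|$. All derivatives of $\cos|\cdot|$ are bounded on $\R^d$, so $\|\cos tu\|\le C$ for $0\le t\le3$. Since $\sin(tu)/u=\int_0^t\cos t'u\,dt'$, the functions $Y_t$ and $f_t$ are bounded and Lipschitz in $t$ in this norm, uniformly in $\beta\le M$. Expanding $a^2$ in cosines gives
\begin{equation*}
\frac{a_m^2-a(|k|)^2}{|k|^2+m^2}=h^2\big[\tfrac12Y_{1/h}+Y_1+Y_{1+1/h}+\tfrac12Y_{2+1/h}\big].
\end{equation*}
Moreover $2Y_1+\frac12Y_2=(2+\cosh\beta+\cos u)Y_1$ and $a_m=1+\cosh\beta+O(1/h)$. From~\eqref{ewald} we conclude that, up to an additive constant,
\begin{equation}
\label{GA}
\hat G_m-A=h^2\,\frac{2+\cosh\beta+\cos u}{(1+\cosh\beta)^2}\,Y_1+O(h).
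\end{equation}
Next, $f_t^2=4(1+\cos u)(1-\cos tu)/u^2$. By~\eqref{gamma}, the sum over $\ell<h$ in $\sum_\ell\gamma_\ell f_{\ell/h}^2$ is a Riemann sum, and the total is within $O(1/h)$ of $(1+\cos u)/(1+\cosh\beta)^2$ times
\begin{equation*}
\frac{1-\cos u}{u^2}+\beta\int_0^1\sinh\beta(1-t)\,\frac{1-\cos tu}{u^2}\,dt=Y_1(u).
\end{equation*}
Together with~\eqref{Tapprox} and~\eqref{GA} this yields, again up to a constant, which $X$ annihilates,
\begin{equation}
\label{R}
R=\frac{h^2\,Y_1(h|k|)}{1+\cosh\beta}+O(hK+h^2/K).
\end{equation}

The leading term is Reggiani's continuum multiplier, which is the transform of a positive measure only for $d\le5$~\cite{reg1}. We need its positivity only in three dimensions, whatever the value of $d$. By~\eqref{Y}, $Y_1$ is the radial Fourier transform of $W(x)=\cosh[\beta(1-|x|)]/(4\pi|x|)$ on the unit ball of $\R^3$. Hence $\psi(u)=Y_1(0)-Y_1(u)$ satisfies
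\begin{multline*}
\psi(u_1)+\psi(u_2)-\psi\big(\sqrt{u_1^2+u_2^2}\big)\\
=\int_{|x|\le1}W(x)(1-\cos u_1x_1)(1-\cos u_2x_2)\,d^3x .
\end{multline*}
Restricting the integral to $[-\frac12,\frac12]^3$ shows that it is at least $c\,\theta(u_1)\theta(u_2)$. We use this to merge the coordinates of $hk$ one at a time, starting with any pair, and find
\begin{equation*}
X[Y_1(h|k|)]=\sum_i\psi(hk_i)-\psi(h|k|)\ge c\,\Theta_h .
\end{equation*}
The error in~\eqref{R} is controlled by~\eqref{smooth}. By~\eqref{diag} with $r=h$, the last term in~\eqref{Psplit} has average at least $-Ch^2e^{-h}\av{\Theta_h}$. Collecting the terms,
\begin{equation*}
\av P\ge\left(ch^2-Ch^2/K-C_Kh\right)\av{\Theta_h}.
\end{equation*}
Choosing first $K$ and then $h_0$, both in terms of $d$ alone, completes the proof of~\eqref{goal}.

The plaquette sum that defines a corner has mean square $4\av{(1-\cos k_i)(1-\cos k_j)}$, and its square is at least $4$ when it is nonzero. Thus $\rho\le4\av{\Theta_1}$. Inequality~\eqref{main} now follows from~\eqref{excess} and~\eqref{goal}, by letting $m\to0$ where needed and integrating over $\nu$.

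To identify the minimizers at $J_h$, note that they make the excess energy~\eqref{excess} vanish for at least one $m\ge0$. Then $\av{\Theta_1}=0$, so $\hat s$ is supported on the axes and $s$ is a sum of functions of single coordinates. Only one of these can be nonconstant, since $s$ takes two values. We may therefore view $s$ as a chain in direction $1$, for which $\av P\ge\av{a^2g_m}/a_m^2$ by~\eqref{chain}. Both $g_m/a_m^2$ and $w_h$ are positive and stay bounded away from zero as $m\to0$. Hence $\av{a^2}=0$ and $D_1(h)=0$.

The first condition means that $s=s'+s''$, where $s'$ changes sign under a shift by $h$ and $s''$ under a shift by $h+1$. A shift by $h(h+1)$ reverses exactly one of the two parts, so $(s'\pm s'')^2=1$. That is, $s's''=0$ and $s'^2+s''^2=1$. The two squares then have both of the coprime periods $h$ and $h+1$ and are constant, so one part vanishes. If $s=s'$, any $h$ consecutive bonds contain an odd number of walls, and if $s=s''$ any $h+1$ do. Because $D_1(h)=0$ this number is at most two, hence exactly one, and $s$ is $s^h$ or $s^{h+1}$.

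In particular $E(s^{h+2})>E(s^{h+1})$ at $J_h$, which means that $J_{h+1}>J_h$. Finally, $0\le w_{\mu,n}\le e^{-\mu|n|}/2\mu$, and by~\eqref{w} the upper bound is approached as $h\to\infty$ (it is $+\infty$ for $\mu=0$). Equation~\eqref{Jh} and Fatou's lemma give $J_h\to J_c$. This proves the main result.

Two ranges of $J$ lie outside the statement. If $J_c$ is finite and $J\ge J_c$, the ferromagnet is a ground state, as follows from $1-\Gamma(x)\le\sum_i|x_i|[1-\Gamma(e_i)]$. At small $J$, numerical studies find checkerboards and other patterns on the scale of the lattice spacing~\cite{low,grousson}, so some lower bound on $J$ is to be expected. We have not evaluated $h_0$, and our proof does not decide the narrowest stripes. Nor does it address positive temperatures, or the oscillating potentials also considered in~\cite{edlund}.

For power laws with $\alpha\le d+1$ we have $J_c=\infty$, and the result applies to all sufficiently large $J$. On any torus whose sides are multiples of $2h$, the ground states for $J_{h-1}<J<J_h$ are then the $2dh$ stripe states. For $d=2$, $\alpha=3$ this is the conjecture discussed in~\cite{fg}, with no restriction on the domain walls. For $\alpha>d+1$ the result applies to an interval below $J_c$, and extends~\cite{gs,dr} to the missing exponents $d+1<\alpha<d+2$. The class~\eqref{class} also contains screened charges $e^{-|x|/L}/|x|$ in $d=2,3$. In $d=2$ it contains the potential $|x|^{-1}-(|x|^2+L^2)^{-1/2}$ of a magnetized layer of thickness $L$, such as a confined ferrofluid, for which $d\nu\propto(1-\cos mL)\,dm$.

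Equations~\eqref{w} and~\eqref{Jh} also determine the width. A mass $m\le1$ contributes an amount of order $\min(h,1/m)^3$ to $J_h$, and the larger masses together contribute a bounded amount. Thus $h$ is of order $J^{1/(d+1-\alpha)}$ for $\alpha<d+1$, and $\ln h$ is of order $J$ for $\alpha=d+1$, in agreement with calculations restricted to stripes~\cite{macisaac,grousson}. By contrast, for $d=2$, $\alpha=1$ the minimum of the Fourier spectrum lies at a wavelength of order $J^{1/3}$, while the true width is of order $J^{1/2}$. In this limit the rounded spherical model of~\cite{edlund} gives the correct morphology but not the correct scale.

To summarize, wide stripes are the exact ground states of every Ising ferromagnet frustrated by a positive superposition of Yukawa potentials, and each corner in a domain wall costs a fixed amount of energy. The required width depends on the dimension but not on the potential. The potential enters only through the couplings $J_h$ at which the width jumps and through the cost of a corner. For this class, the universality proposed in~\cite{edlund} is a theorem.

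\end{document}
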